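\documentclass[leqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\gt}{\tilde g}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ep}{\epsilon}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Lie}{\mathcal L}

\begin{document}

\title{Backwards uniqueness of the Ricci flow at a singular time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Type I Ricci flow on a closed four-manifold is determined, up to coverings, by any open piece of the metric it leaves behind at the singular time. The same is true in every dimension for a class of complete, possibly singular solutions which contains those of bounded curvature. The proof continues the solution around the singular time in the complex plane.
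\end{abstract}

\maketitle

\section{Introduction}

Let $g(t)$, $0\le t<T<\infty$, be complete metrics on a connected $n$-manifold $M$ which evolve by the Ricci flow
\begin{equation}\label{eq:rf}
\partial_t g=-2\Rc(g).
\end{equation}
While the curvature stays uniformly bounded, any one time-slice determines all the others. For later slices this is due to Hamilton \cite{H} and Chen--Zhu \cite{CZ}, and for earlier ones to Kotschwar \cite{K1}. We are concerned with what remains of Kotschwar's theorem when $T$ is a singular time.

Call a point \emph{regular} if the curvature is bounded on one of its neighborhoods for $t\in[0,T)$. On the set of regular points, $g(t)$ extends smoothly to $t=T$ by Shi's estimates \cite{S}. The limit $g(T)$ is in general incomplete and of unbounded curvature, and its domain may be disconnected. The solution is of \emph{Type I} if $|\Rm|\le K/(T-t)$ for some $K$. Our main result is the following.

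\begin{theorem}\label{thm:main}
Let $g(t)$, $\gt(t)$, $t\in[0,T)$, be Type I solutions to \eqref{eq:rf} on closed connected manifolds $M$, $\tilde M$ of dimension $n\le4$. Suppose that $\varphi:(U,g(T))\to(\tilde U,\gt(T))$ is an isometry between nonempty connected open sets of regular points. Then $\varphi^*\gt(t)=g(t)$ on $U$ for all $t\in[0,T]$. Moreover, each local lift of $\varphi$ extends to a diffeomorphism of the universal covers which is an isometry for every $t\in[0,T)$.
\end{theorem}

Nothing is assumed about the singular sets or the singularity models. The latter are shrinking solitons, which are unclassified in dimension four and need be neither cylinders nor asymptotically conical \cite{BCCD}. In arbitrary dimension we obtain the same conclusion for the following class.

\begin{definition}\label{def:tame}
A complete Type I solution is \emph{tame} if there is a finite set $\Sc\subset M$ such that
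\[
(T-t_j)^{3/2}|\nabla\Rc|(x_j,t_j)\to0\quad\text{whenever}\quad t_j\to T\ \text{ and }\ \frac{d_{g(t_j)}(x_j,\Sc)}{\sqrt{T-t_j}}\to\infty .
\]
The distance to the empty set is understood to be infinite.
\end{definition}

\begin{theorem}\label{thm:general}
The conclusions of Theorem \ref{thm:main} hold for any two tame solutions, compact or not, in any dimension.
\end{theorem}

A complete solution of bounded curvature is tame with $\Sc=\emptyset$, so Theorem 1 of \cite{K1} is a special case, with $U=M$ and $\varphi=\operatorname{Id}$. Tameness also permits conical singularities, singularities modelled on products of Euclidean spaces with positive Einstein manifolds, and mixtures of the two.

The two applications in \cite{K1} carry over to the singular time, and their hypotheses become local.

\begin{theorem}\label{thm:app}
Let $g(t)$ be as in Theorem \ref{thm:main} or Theorem \ref{thm:general}, with $M$ simply connected.
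\begin{enumerate}
\item Every $g(T)$-isometry between connected open sets of regular points extends to a map which is an isometry of $(M,g(t))$ for all $t<T$.
\item If $g(T)$ satisfies a Ricci soliton equation on a nonempty open set, then $(M,g(t))$ is a Ricci soliton for all $t<T$.
\end{enumerate}
\end{theorem}

The closest earlier results for the Ricci flow concern noncompact ends. Kotschwar and Wang proved uniqueness theorems for asymptotically conical \cite{KW1} and asymptotically cylindrical \cite{KW2} shrinking solitons, and Kotschwar \cite{K3} treated solutions which terminate in a cone on an end. These arguments descend from that of Escauriaza--Seregin--\v Sver\'ak \cite{ESS} and draw on information at spatial infinity. For compact mean curvature flows, Daniels-Holgate and Hershkovits \cite{DH} established backwards uniqueness at asymptotically conical singularities. With Sz\'ekelyhidi \cite{DHS}, they proved a version for the conjugate linearized equation at nondegenerate cylindrical ones.

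There are two obstacles to extending the method of \cite{K1}. First, it compares the two solutions on the whole manifold, and here we have no identification of them outside $U$. The comparison cannot be confined to $U$, since a local solution of the heat equation may vanish at the final time without vanishing earlier. Second, local arguments show that the difference is $O(e^{-c/(T-t)})$. On a Type I background, the usual convexity estimates bound even a solution of the linear heat equation from below only by $\exp(-C(T-t)^{-CK})$. For large $K$ these two rates are compatible.

We therefore study each solution separately. We show that at a regular point $x$, the function $t\mapsto g(x,t)$ extends holomorphically to a sector with vertex $T$ and opening greater than $\pi$. In such a sector the local decay rate already forces the difference to vanish, as in Watson's uniqueness theorem for asymptotic series. Analyticity at nonsingular times is due to Kotschwar \cite{K2}. The idea of going around a blow-up time in the complex plane was introduced for semilinear heat equations by Masuda \cite{M}; see also \cite{St}. Near the points of $\Sc$ we must dilate space by a complex factor as well, in the manner of the exterior complex scaling of spectral theory \cite{Si}.

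One would like to prove Theorem \ref{thm:main} for all solutions on closed manifolds, and we do not. Our argument does not reach Type II singularities. For $n\ge5$, a Type I solution may have blow-up limits which split a line without being self-similar, and then it is not tame.

Section \ref{sec:red} reduces uniqueness to holomorphic continuation, and Section \ref{sec:cont} carries out the continuation for tame solutions. In Section \ref{sec:four} we prove that closed Type I solutions in dimension four are tame. The theorems above are deduced in Section \ref{sec:proofs}.

\section{Reduction to a continuation problem}\label{sec:red}

We say that a solution is \emph{sectorial} at $x$ if $\sigma\mapsto g(x,T-e^{-\sigma})$ extends to a bounded holomorphic map from some half-strip
\[
\{\re\sigma>\sigma_0,\ |\im\sigma|<7/4\}
\]
to the complex symmetric forms on $T_xM$. What matters is that $7/4>\pi/2$.

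\begin{proposition}\label{prop:red}
Let $g(t)$, $\gt(t)$ be smooth, possibly incomplete solutions to \eqref{eq:rf} on $U\times[T_0,T]$ with $g(T)=\gt(T)$. If both are sectorial at $x_0\in U$, then $g(x_0,t)=\gt(x_0,t)$ for $t$ near $T$.
\end{proposition}

The proof rests on a local estimate of a familiar kind (cf.\ \cite{ESS}). We derive it by adding a spatial term to the weight of Lees--Protter \cite{LP}.

\begin{lemma}\label{lem:decay}
For any two smooth solutions on $U\times[T_0,T]$ with $g(T)=\gt(T)$, there are $C,c>0$ such that $|g-\gt|(x_0,t)\le Ce^{-c/(T-t)}$.
\end{lemma}

\begin{proof}
Put $\tau=T-t$ and work on a closed coordinate ball $\{|x|\le3\}$ centered at $x_0$. Let $X$ consist of the components of $\Rm-\widetilde{\Rm}$ and $\nabla\Rm-\tilde\nabla\widetilde{\Rm}$. Let $Y$ consist of those of $g-\gt$, $\Gamma-\tilde\Gamma$ and $\nabla(\Gamma-\tilde\Gamma)$. Both vanish at $\tau=0$, and the pointwise computations of \cite[\S2]{K1} give
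\begin{equation}\label{eq:sys}
|(\partial_\tau+\Delta_0)X|+|\partial_\tau Y|\le C(|X|+|\partial X|+|Y|),\qquad\Delta_0=\partial_ig^{ij}\partial_j .
\end{equation}

For large parameters $\Lambda$, $\mu$, set $\eta=(\Lambda\mu)^{-1}$ and $\phi=-\mu\log(\tau+\eta)-\mu|x|^2$. Norms will be those of $L^2(dx\,d\tau)$ over $0\le\tau\le3\eta$. Suppose $u$ is smooth and vanishes near $|x|=3$ and at $\tau=0,3\eta$. With $w=e^\phi u$, we have $e^\phi(\partial_\tau+\Delta_0)u=Sw+Aw$, where
\[
S=\Delta_0+g^{ij}\phi_i\phi_j-\phi_\tau,\qquad A=\partial_\tau-2g^{ij}\phi_i\partial_j-\Delta_0\phi .
\]
Here $\phi_\tau$ is independent of $x$, $|\phi_\tau|\le\Lambda\mu^2$, and $\phi_{\tau\tau}\ge\Lambda^2\mu^3/16$. Integration by parts therefore yields
\begin{align*}
2(Sw,Aw)&\ge(\Lambda^2/16-C)\mu^3\|w\|^2-C\mu\|\partial w\|^2,\\
\|\partial w\|^2&\le C\|Sw\|\|w\|+C\Lambda\mu^2\|w\|^2,
\end{align*}
with $C$ independent of $\Lambda$ and $\mu$. Also $(e^\phi\partial_\tau u,w)=(|\phi_\tau|w,w)$. Fixing $\Lambda$ large, we obtain, for $\mu\ge1$,
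\begin{gather*}
\mu^3\|e^\phi u\|^2+\mu\|e^\phi\partial u\|^2\le C\|e^\phi(\partial_\tau+\Delta_0)u\|^2,\\
\mu\|e^\phi u\|\le C\|e^\phi\partial_\tau u\|.
\end{gather*}

Apply these inequalities to $\zeta X$ and $\zeta Y$ respectively, where $\zeta$ is a cut-off function equal to one on $\{|x|\le2,\ \tau\le2\eta\}$. For large $\mu$ the terms from the right side of \eqref{eq:sys} are absorbed. The remaining terms are $O(\mu)$ and are supported where $e^\phi\le(3\eta)^{-\mu}$. On the set $Q=\{|x|\le1/2,\ \tau\le\eta\}$ we have $e^\phi\ge(2e^{1/4}\eta)^{-\mu}$. Since $2e^{1/4}<3$, it follows that $\|Y\|_{L^2(Q)}\le Ce^{-c/\eta}$ for all small $\eta$. As $Y$ is Lipschitz, a bound of the same form holds pointwise on $Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:red}]
Regard a component of $(g-\gt)(x_0,T-e^{-\sigma})$ as a function $F$ of $\xi=e^{2\pi\sigma/7}$. It is bounded and holomorphic on a half-plane $\re\xi\ge\xi_0$. By Lemma \ref{lem:decay} it is $O(\exp(-c\xi^{7/(2\pi)}))$ on the real axis, and $7/(2\pi)>1$. For any $a>0$, the Phragm\'en--Lindel\"of principle shows that $e^{a(\xi-\xi_0)}F$ is bounded in each of the two quadrants. It is then bounded by $\sup|F|$ in the half-plane. Letting $a\to\infty$ gives $F\equiv0$.
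\end{proof}

\section{Complex time and a general continuation theorem}\label{sec:cont}

The goal of this section is the following result.

\begin{theorem}\label{thm:sector}
A tame solution is sectorial at each of its regular points.
\end{theorem}

We work with the rescaled metrics $G(\sigma)=e^\sigma g(T-e^{-\sigma})$, which satisfy
\begin{equation}\label{eq:res}
\partial_\sigma G=G-2\Rc(G).
\end{equation}
For a Type I solution, their curvature and all of its derivatives are bounded uniformly for large $\sigma$. Equation \eqref{eq:res} implies $\partial_\sigma\Rc=\Delta_L^G\Rc$, where
\begin{equation}\label{eq:lich}
\Delta_L^Gv_{ij}=G^{pq}\left(\nabla_p\nabla_qv_{ij}-[\nabla_p,\nabla_i]v_{jq}-[\nabla_p,\nabla_j]v_{iq}\right)
\end{equation}
is the Lichnerowicz Laplacian. These formulas remain valid for \emph{complex metrics}, that is, nondegenerate complex symmetric two-tensors on a real manifold.

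For a Riemannian metric $\gamma$ and $s\in\mathbb C$, put
\[
P_\gamma(s)=e^s(\gamma-2\Rc(\gamma))+2\Rc(\gamma).
\]
This solves \eqref{eq:res} if $\Rc(\gamma)$ is parallel.

\begin{lemma}\label{lem:par}
Let $G_j$ be complete real solutions to \eqref{eq:res} with a common curvature bound, defined on intervals exhausting $\mathbb R$, and let $\gamma_j=G_j(0)$. Suppose $\nabla\Rc(G_j)\to0$ on bounded space-time neighborhoods of $(x_j,0)$. Then $G_j-P_{\gamma_j}\to0$ there with all derivatives, and the eigenvalues of $2\Rc(\gamma_j)$ at $x_j$ accumulate only in $[0,1]$.
\end{lemma}

\begin{proof}
By Shi's estimates and interpolation, all derivatives of $\Rc(G_j)$ tend to zero. By \eqref{eq:lich}, $\Rc(G_j)-\Rc(\gamma_j)\to0$ smoothly, and we integrate \eqref{eq:res}. Since $G_j$ is positive, a limiting eigenvalue $\lambda$ satisfies $(1-\lambda)e^s+\lambda\ge0$ for every real $s$.
\end{proof}

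We will solve equations along rays from the origin in the convex sets
\[
D_\theta=\{\sigma:\ |\im\sigma|\le\min(\re\sigma,\theta),\ \re\sigma\le2\},\qquad0<\theta\le2 .
\]
Call a bounded family $G(\sigma)$ \emph{parabolic} on $D_\theta$ if $\re(|\sigma|G(\sigma)/\sigma)\ge c\gamma$ for some $c>0$ and all $\sigma\in D_\theta\setminus\{0\}$. Then $G$ has a bounded inverse and $\re(\sigma G^{-1})\ge c'|\sigma|\gamma^{-1}$. The condition is stable under small perturbations. Our basic example is that
\begin{equation}\label{eq:ex}
P_\gamma(\chi\sigma+ib)\text{ is parabolic on }D_2
\end{equation}
with uniform constants, if $0\le2\Rc(\gamma)\le\gamma$, $0\le\chi\le1$ and $|b|\le1/10$. Indeed, its eigenvalues are convex combinations of $1$ and $e^{\chi\sigma+ib}$. If $\alpha=\arg\sigma\in[0,\pi/4]$, then after division by $\sigma$ these two numbers have arguments between $-\alpha-1/10$ and $2\tan\alpha-\alpha+1/10<1.32<\pi/2$.

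\subsection{Two extension lemmas}

The first lemma concerns systems
\begin{equation}\label{eq:abs}
\partial_\sigma v_1=v_1-2v_2,\qquad\partial_\sigma v_2=Lv+F(v)
\end{equation}
for a pair $v=(v_1,v_2)$ of complex symmetric two-tensors on a pointed manifold $(N,\gamma,x_0)$. Here $Lv$ is the sum of $a^{ij}\nabla_i\nabla_jv_2$ and a linear function of the $2$-jet of $v_1$, the $1$-jet of $v_2$, and the $1$-jet of $v_2$ at $x_0$. The term $F$ is a function of the $2$-jet of $v$ and the $1$-jet of $v_2$ at $x_0$. Both may depend on $(x,\sigma)$. We fix $\alpha\in(0,1)$ and write $\|\cdot\|_\alpha$, $\|\cdot\|_{2+\alpha}$ for the uniform parabolic H\"older norms.

\begin{lemma}\label{lem:pert}
Let $\gamma$ be complete, with $|\nabla^l\Rm|\le\Lambda$ for $l\le4$. Suppose that $F$ and the coefficients of $L$ are holomorphic for $\sigma$ within $\Lambda^{-1}$ of $D_\theta$ and for jets of size at most $\Lambda^{-1}$, and are bounded there by $\Lambda$ in $C^1$. Suppose also that $\re(\sigma a)\ge\Lambda^{-1}|\sigma|\gamma^{-1}$ on $D_\theta$. Then there are $\bar\ep,C>0$, depending only on $n$ and $\Lambda$, with the following property.

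Assume that $\|v^0\|_{C^3}\le\ep\le\bar\ep$, and that at $v=0$, $F$ and its first derivatives in the jet variables have $C^1$ norm at most $\ep$. Then \eqref{eq:abs} has a solution on $N\times[0,2]$ with $v(0)=v^0$, which is the only one with $\|v\|_{2+\alpha}\le C\bar\ep$. It extends to a holomorphic map $\operatorname{int}D_\theta\to C^2(N)$ of norm at most $C\ep$.
\end{lemma}

\begin{proof}
Restrict the system to a segment $[0,z]\subset D_\theta$, parametrized by arclength. When $F$ is replaced by a given source $f$, the problem has a unique solution, and
\[
\|v\|_{2+\alpha}\le C(\|v^0\|_{C^3}+\|f\|_\alpha).
\]
To see this, note that the principal part in $v_2$ is uniformly strongly parabolic. Thus the Schauder estimates \cite[Ch.~VII]{LSU} apply on balls of a fixed size in the tangent spaces, after pulling back by the exponential map. The remaining terms are absorbed on short time intervals: those in $v_2$ are of lower order, and $v_1$ is obtained from $v_2$ by integration in time. Iteration gives the estimate. Existence follows by the method of continuity, starting from the heat equation.

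For small $v$ and $w$ we have
\[
\|F(v)-F(w)\|_\alpha\le C(\ep+\|v\|_{2+\alpha}+\|w\|_{2+\alpha})\|v-w\|_{2+\alpha}.
\]
The contraction principle thus solves \eqref{eq:abs} along the segment, with the stated bound and uniqueness.

Finally we use the parameter trick (cf.\ \cite{A}). Write the segment as $\sigma=sz$, $s\in[0,1]$, and denote the solution by $v(s;z)$. The equation depends holomorphically on $z\in\operatorname{int}D_\theta$, hence so do the iterates and their limit. By uniqueness $v(s;z)=v(1;sz)$, so $z\mapsto v(1;z)$ is the required extension.
\end{proof}

\begin{lemma}\label{lem:interp}
Let $B\subset\mathbb R^n$ be a ball and $D\subset\mathbb C$ a domain containing a real interval $I$. Let $u_j(x,s)$ be continuous and uniformly bounded on $B\times D$, and holomorphic in $s$. Suppose that $u_j$ is smooth on $B\times I$ and that $u_j(\cdot,s)\to0$ in $C^\infty(B)$, uniformly for $s\in I$. Then $u_j\to0$ in $C^\infty_{loc}(B\times D)$.
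\end{lemma}

\begin{proof}
Multiply by a cut-off function in $x$ and take the Fourier transform. The result is bounded on $D$, and on $I$ it is at most $\ep_{j,l}(1+|\xi|)^{-l}$, where $\ep_{j,l}\to0$ for each $l$. By the two-constants theorem, on a compact subset of $D$ it is at most $C\ep_{j,l}^\beta(1+|\xi|)^{-\beta l}$, with $\beta>0$ independent of $j$, $l$ and $\xi$.
\end{proof}

\subsection{Complex dilations of a shrinking soliton}

Let $(N,h,f)$ be a complete noncompact shrinking soliton of bounded curvature, with
\[
\Rc+\nabla^2f=h/2,\qquad R+|\nabla f|^2=f,
\]
and assume that $|\nabla\Rc|\to0$ at infinity. The function $f$ is proper \cite{CaZ}. The field $Z=\nabla f$ satisfies $|Z|\le\sqrt f$, and its derivatives of positive order are bounded. If $\Phi_s$ is its flow, then $H(s)=\Phi_s^*h$ solves \eqref{eq:res} for $s\in\mathbb R$. Consider the statement:

\smallskip
\noindent$(C_\theta)$\quad\emph{For some $\ell$, $H$ has a bounded continuous extension, holomorphic in $s$, to $\{f>\ell\}\times\{|\re s|<3,\ |\im s|<\theta\}$.}
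\smallskip

\noindent Since $H(s+s_0)=\Phi_{s_0}^*H(s)$, we get an equivalent statement if $\re s$ ranges over any other bounded open interval. If $(C_\theta)$ holds, Lemmas \ref{lem:par} and \ref{lem:interp}, applied in exponential charts, give
\begin{equation}\label{eq:asym}
H(s)-P_h(s)\to0\quad\text{at infinity with all derivatives},
\end{equation}
locally uniformly in $s$. The eigenvalues of $2\Rc(h)$ accumulate in $[0,1]$ at infinity.

For a smooth function $\psi$ on $N$, define
\[
H[\psi]_x(X,Y)=H(\psi(x))_x\big(X+d\psi(X)Z,\ Y+d\psi(Y)Z\big).
\]
If $\psi$ is real, this is the pull-back of $h$ by $x\mapsto\Phi_{\psi(x)}(x)$. The formula also makes sense for complex $\psi$ wherever $H(\psi(x))$ has been defined.

Fix a smooth $\chi:\mathbb R\to[0,1]$ which vanishes on $(-\infty,2]$ and equals one on $[3,\infty)$, and put $\chi_\ell=\chi(\log f/\log\ell)$. As $\ell\to\infty$, both $d\chi_\ell$ and $Z\otimes d\chi_\ell$ tend to zero uniformly with all derivatives. Suppose $\psi=c_0+c_1\chi_\ell$ takes values in a fixed compact subset of the rectangle in $(C_\theta)$. Then by \eqref{eq:asym},
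\begin{equation}\label{eq:twist}
H[\psi]-P_h(\psi)\to0\quad\text{on }\{f\ge\ell\}\text{ as }\ell\to\infty,
\end{equation}
uniformly with all derivatives.

\begin{lemma}\label{lem:ends}
The statement $(C_\theta)$ holds for some $\theta>7/4$.
\end{lemma}

\begin{proof}
Assume $(C_\theta)$ with $\theta\le2$, and let $0<\theta'<\theta$ and $0<b<\min(\theta,1/10)$. We first show that $(C_{\theta'+b})$ holds. On $\{f\ge\ell\}$, with $\ell$ large, set
\[
G(\sigma)=H[\sigma+ib\chi_\ell],\qquad\bar G(\sigma)=P_h(\sigma+ib\chi_\ell).
\]
The family $G$ is defined for $\sigma\in[0,2]$. On the collar $\{\ell\le f\le\ell^2\}$ it equals $H(\sigma)$, and so is holomorphic on a neighborhood of $D_{\theta'}$. It solves \eqref{eq:res}. Indeed, $H[\sigma+c\chi_\ell]$ does so for real $c$, being a pull-back of $H(\sigma)$ by a fixed map, and it is nondegenerate and holomorphic in $c$ for $|c|\le b$.

It follows that $v=(G-\bar G,\ \Rc(G)-\Rc(h))$ solves a system \eqref{eq:abs} in which
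\[
Lv+F(v)=\Delta_L^{\bar G+v_1}(\Rc(h)+v_2)
\]
and $L$ is the linearization at $v=0$. Here $a=\bar G^{-1}$, and $\bar G$ is parabolic by \eqref{eq:ex}, uniformly for large $\ell$. As $\ell\to\infty$, the derivatives of $\bar G$ and $\Rc(h)$ tend to zero, so $F(0)\to0$ by \eqref{eq:lich}. By \eqref{eq:twist}, $v\to0$ smoothly, both for real $\sigma$ and on the collar.

Let $\zeta$, $\zeta'$ be cut-off functions of $f/\ell$, with $\zeta'$ rising from $0$ to $1$ on $\{\ell\le f\le2\ell\}$ and $\zeta$ doing so on $\{2\ell\le f\le3\ell\}$. Their derivatives are uniformly bounded. On $N\times[0,2]$, the pair $w=\zeta v$ satisfies $\partial_\sigma w_1=w_1-2w_2$ and
\[
\partial_\sigma w_2=\zeta'Lw+(1-\zeta')\Delta w_2+[\zeta,L]v+\zeta F\big(w+(1-\zeta)v\big).
\]
The last two terms involve $v$ only on the collar, where it is already holomorphic and small. Lemma \ref{lem:pert} therefore extends $w$ to $\operatorname{int}D_{\theta'}$ when $\ell$ is large. On $\{f>\ell^3\}$ we have $\bar G+w_1=H(\sigma+ib)$ for real $\sigma$. Thus $H$ extends boundedly to $\theta'<\re s<2$, $0\le\im s<\theta'+b$, and reflection gives $(C_{\theta'+b})$.

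Finitely many such steps prove the lemma, once $(C_\theta)$ is known for some $\theta>0$. For this, take $\gamma=\lambda h$ with $\lambda$ large. The solution of \eqref{eq:res} starting from $\gamma$ is
\[
G(\sigma)=e^\sigma\lambda\tau H(-\log\tau),\qquad\tau=1-(1-e^{-\sigma})/\lambda .
\]
Its curvature and all derivatives of the curvature are $O(1/\lambda)$ on $N\times[0,2]$. So Lemma \ref{lem:pert} applies to $(G-P_\gamma,\ \Rc(G)-\Rc(\gamma))$ without any cut-off. It extends $H$ boundedly to a complex neighborhood of a real point, which suffices. (Compare \cite{K2}.)
\end{proof}

From now on we write $D=D_{7/4}$.

\begin{lemma}\label{lem:model}
There are smooth complex metrics $\hat G(\sigma)$ and complex vector fields $V(\sigma)$ on $N$, holomorphic near $D$ and real for real $\sigma$, such that
\begin{equation}\label{eq:model}
\partial_\sigma\hat G=\hat G-2\Rc(\hat G)-\Lie_V\hat G,\qquad\hat G(0)=h .
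\end{equation}
Moreover, $\hat G$ is parabolic on $D$, $V$ is supported in a fixed compact set, and $\hat G-P_h\to0$ at infinity with all derivatives.
\end{lemma}

\begin{proof}
For a fixed large $\ell$, take
\[
\hat G(\sigma)=H[\sigma\chi_\ell],\qquad V=(1-\chi_\ell)Z',\qquad Z'=\frac{Z}{1+\sigma\,d\chi_\ell(Z)} .
\]
On $\{f\le\ell^2\}$ we have $\hat G=h$. Parabolicity and the behavior at infinity follow from \eqref{eq:ex}, \eqref{eq:asym} and \eqref{eq:twist}. For real $\sigma$, the pair $(\hat G,Z')$ is the pull-back of $(h,Z)$ by $x\mapsto\Phi_{\sigma\chi_\ell(x)}(x)$. Hence $\hat G-2\Rc(\hat G)=\Lie_{Z'}\hat G$ and $\partial_\sigma\hat G=\Lie_{\chi_\ell Z'}\hat G$. This gives \eqref{eq:model} for real $\sigma$, and then for all $\sigma$ by the identity theorem.
\end{proof}

\subsection{Continuation of tame solutions}

We use the theorem of Naber \cite{N} and Enders--M\"uller--Topping \cite[\S2]{EMT}. It states that for a complete Type I solution, a point $p$, and $\sigma_j\to\infty$, the pointed flows $(M,G(\sigma_j+\cdot),p)$ subconverge smoothly to the flow $\Phi_s^*h$ of a complete, possibly flat, gradient shrinking soliton.

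\begin{proof}[Proof of Theorem \ref{thm:sector}]
Let $x_0$ be regular and $\sigma_j\to\infty$. We show that, along a subsequence, the functions $\sigma\mapsto g(x_0,T-e^{-\sigma_j-\sigma})$ extend holomorphically to $\operatorname{int}D$ and converge uniformly there to $g(x_0,T)$. It will follow that there are uniformly bounded extensions to $\sigma_0+\operatorname{int}D$ for all large $\sigma_0$. These agree on overlaps and cover the required half-strip.

Put $\gamma_j=G(\sigma_j)$. Pass to a subsequence so that $(M,\gamma_j,p)$ converges to a soliton $(N_p,h_p)$ for each $p\in\Sc$. Discard the points with flat limits, and keep only one point from each group at bounded distance. After passing to a further subsequence, the remaining points move infinitely far from each other, and also from $x_0$, where the limit is flat. In particular each $N_p$ is noncompact. By tameness, Lemma \ref{lem:par} applies along any sequence whose distance from these points diverges. Likewise $|\nabla\Rc(h_p)|\to0$ at infinity.

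Let $\hat G_p$, $V_p$ be given by Lemma \ref{lem:model}. Choose $r_j\to\infty$ so slowly that the balls $B_{\gamma_j}(p,2r_j)$ are disjoint and can be identified with subsets of $N_p$ on which $\gamma_j-h_p\to0$ uniformly with all derivatives. Let $\zeta_{p,j}$ be cut-off functions with bounded derivatives, supported in these balls and equal to one on $B_{\gamma_j}(p,r_j)$. Define
\[
\bar G_j=P_{\gamma_j}+\sum_p\zeta_{p,j}(\hat G_p-P_{h_p}),\qquad V_j=\sum_pV_p .
\]
Then $\bar G_j(0)=\gamma_j$, and $\bar G_j$, $V_j$ and their derivatives are bounded independently of $j$. We claim that the $\bar G_j$ are uniformly parabolic on $D$ for large $j$, and that
\begin{equation}\label{eq:err}
\partial_\sigma\bar G_j-\bar G_j+2\Rc(\bar G_j)+\Lie_{V_j}\bar G_j\to0
\end{equation}
with all derivatives, uniformly on $M$ and for $\sigma$ near $D$. It suffices to test this along sequences of points. At bounded distance from some $p$, $\bar G_j$ converges to $\hat G_p$. At diverging distance, $V_j=0$ and $\bar G_j-P_{\gamma_j}\to0$. There \eqref{eq:ex} and Lemma \ref{lem:par} give parabolicity. Moreover the $\gamma_j$-derivatives of $\bar G_j$ tend to zero, so $\Rc(\bar G_j)-\Rc(\gamma_j)\to0$. This proves the claim.

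We now use DeTurck's gauge \cite{D}, modified so that it does not move $x_0$. For a complex tangent vector $X$ at $x_0$, let $\iota X$ be its radially parallel extension, cut off outside the nearly Euclidean ball $B_{\gamma_j}(x_0,1)$. Consider the problem
\begin{gather*}
\partial_\sigma J=J-2\Rc(J)+\Lie_YJ,\qquad J(0)=\gamma_j,\\
Y=W-\iota(W(x_0))-V_j,\qquad W^c=J^{ab}\big(\Gamma(J)-\Gamma(\bar G_j)\big)^c_{ab}.
\end{gather*}
For $v_2=J-\bar G_j$, this is the second equation of a system \eqref{eq:abs} with $a=\bar G_j^{-1}$, in which $v_1$ plays no role. We take $L$ to be the linearization at zero, and then $F(0)\to0$ by \eqref{eq:err}. For large $j$, Lemma \ref{lem:pert} gives a solution $J_j$ which is holomorphic on $\operatorname{int}D$, with $J_j-\bar G_j\to0$ uniformly in $C^2$.

For $\sigma\in[0,2]$, $J_j$ is real by uniqueness and smooth by parabolic regularity. It is complete with bounded curvature, and $Y$ is bounded. If $\psi_\sigma$ is the flow of $-Y$, then $\psi_\sigma^*J_j$ solves \eqref{eq:res}. By \cite{CZ} it equals $G(\sigma_j+\sigma)$. Since $Y(x_0)=0$, the map $\psi_\sigma$ fixes $x_0$, and its differential $B(\sigma)$ there solves
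\[
B'=-\nabla Y(x_0)B,\qquad B(0)=\operatorname{Id}.
\]
The coefficient is holomorphic on $\operatorname{int}D$ and tends to zero uniformly. So $B$ extends holomorphically and tends to the identity. Hence
\[
g(x_0,T-e^{-\sigma_j-\sigma})=e^{-\sigma_j-\sigma}B(\sigma)^*J_j(x_0,\sigma)
\]
extends to $\operatorname{int}D$, where $B^*$ denotes the complex bilinear pull-back. It converges to $g(x_0,T)$ because $\bar G_j-e^\sigma\gamma_j\to0$ at $x_0$.
\end{proof}

\section{Type I solutions in dimension four}\label{sec:four}

In this section we prove the following structure theorem.

\begin{theorem}\label{thm:tame}
Every Type I solution on a closed four-manifold is tame.
\end{theorem}

Fix such a solution. A \emph{limit solution} is a pointed limit $(N,G(\sigma),x)$, $\sigma\in\mathbb R$, of flows $(M,G(\sigma_j+\cdot),x_j)$ with $\sigma_j\to\infty$. By Perelman's noncollapsing theorem \cite{P}, every such sequence subconverges. Limit solutions form a compact family, closed under time translation and change of base point. Each corresponds to a noncollapsed Type I ancient Ricci flow. Constants below are uniform over this family.

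Write $r_\sigma=d_{G(\sigma)}(x,\cdot)$. By \cite[Lemma 8.3]{P}, in the barrier sense,
\begin{equation}\label{eq:dist}
\partial_\sigma r\ge r/2-C,\qquad(\partial_\sigma-\Delta)r\ge r/2-C\ \text{ where }r\ge1 .
\end{equation}
For $m=2,3$, let $\mathcal K_m$ be the cone of curvature tensors of the round cylinders $\mathbb R^{4-m}\times S^m$, of all radii and in all positions, together with $0$. Let $\mathcal K_0=\{0\}$. Define
\begin{gather*}
\omega_m=\operatorname{dist}(\Rm,\mathcal K_m)+|\nabla\Rm|+|\nabla^2\Rm|,\\
\delta_m(x,\sigma)=\sup\big(e^{-r_\sigma}\omega_m(\cdot,\sigma)\big),\qquad\delta=\min(\delta_2,\delta_3).
\end{gather*}
Since $\omega_m$ is bounded, $\delta_m$ is continuous under pointed convergence. Also, $\delta$ vanishes exactly when the slice is flat or covered by a round cylinder. For $0\le s\le S$,
\begin{equation}\label{eq:grow}
\omega_m(\cdot,\sigma+s)\le C_S\,\delta_m(x,\sigma)e^{r_\sigma}\le C_S'\,\delta_m(x,\sigma)\exp(e^{-s/2}r_{\sigma+s}).
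\end{equation}
Indeed, $u=|\nabla\Rm|^2+|\nabla^2\Rm|^2$ satisfies $\partial_\sigma u\le\Delta u+Cu$, and the maximum principle applies. The cone $\mathcal K_m$ is invariant under the reaction terms in the evolution of $\Rm$, so $\partial_\sigma\operatorname{dist}(\Rm,\mathcal K_m)\le C\omega_m$. The second inequality in \eqref{eq:grow} comes from \eqref{eq:dist}. By interior estimates, each $|\nabla^l\Rm|$ with $l\ge1$ obeys a bound of the same form for $s\ge1$.

The main step is a Liouville theorem in the spirit of Merle--Zaag \cite{MZ}. Its proof separates a linear from a quadratic mode. A far more detailed study of this dichotomy for ancient cylindrical Ricci flows has been made by Bamler and Lai \cite{BL}, but the Type I bound allows a short direct argument.

\begin{proposition}\label{prop:liou}
There is $\ep_0>0$ such that a limit solution with $\delta(x,\sigma)\le\ep_0$ for all $\sigma\le0$ has $\delta\equiv0$.
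\end{proposition}

\subsection{Estimates near a cylinder}

Fix $m\in\{2,3\}$, and put $k=4-m$, $\rho_0=\sqrt{2(m-1)}$ and $z=R-m/2$. Since $\partial_\sigma R=\Delta R+2|\Rc|^2-R$, at the base point we have
\begin{equation}\label{eq:z}
z'=\tfrac2mRz+O(\delta_m)=z+\tfrac2mz^2+O(\delta_m).
\end{equation}
Near $\mathcal K_m\setminus\{0\}$, let $\pi$ be the nearest-point projection, and set
\[
\Ec=(\Rm-\pi(\Rm),\ \nabla\Rm,\ \nabla^2\Rm).
\]
For a polynomial $p(y)$ of degree at most two on $\mathbb R^k$, consider the metric $\gamma_p=dy^2+(\rho_0+p)^2g_{S^m}$. Let $\Ec[p]$ and $z[p]$ be the derivatives of $\Ec$ and $z$ along $\gamma_{\ep p}$ at $\ep=0$. Then
\begin{equation}\label{eq:modes}
|\Ec[p]|\le C(|\nabla p|+|\nabla^2p|),\qquad z[p]=-\frac m{\rho_0}(p+2\Delta p).
\end{equation}

Consider limit solutions $(N_j,G_j,x_j)$ with $z(x_j,0)\to0$ and $\delta_m(x_j,0)\le\ep_j$, where $0<\ep_j\to0$. At times $s\ge0$ they subconverge to a quotient of the cylinder. We pull them back to an exhaustion of $\mathbb R^k\times S^m$, with the base point over the origin. At each time we use a coordinate $y$ in which the limit metric is $\gamma_0$. By \eqref{eq:grow}, $\Ec/\ep_j$ subconverges for $s\ge1$ to a limit $\Ec_\infty(s)$.

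\begin{lemma}\label{lem:lin}
There are uniform constants $C$, $s_0$ such that for each $s\ge s_0$,
\[
|\Ec_\infty(s)-\Ec[p_s]|\le Ce^{-s/4}e^{|y|}
\]
for some polynomial $p_s$ of degree at most two, with coefficients bounded by $Ce^{s/2}$.
\end{lemma}

\begin{proof}
We first find good coordinates at $s=1$. Write $O(\ep_j)$ for a quantity which, after division by $\ep_j$, subconverges smoothly on compact sets to a limit whose $l$-th derivatives are at most $C_l(1+|y|)^{C_l}e^{|y|}$, with uniform $C_l$.

Let $\mathcal V$ be spanned by the eigenvectors of the $m$ largest Ricci eigenvalues, and let $\mathcal H=\mathcal V^\perp$. Define $\rho_j$ by $m(m-1)\rho_j^{-2}=R(x_j,1)$. On $\mathbb R\oplus\mathcal H^*$ and $\mathbb R\oplus\mathcal V^*$, consider the connections
\[
(u,\xi)\mapsto(du-\xi,\ \nabla^{\mathcal H}\xi),\qquad(u,\xi)\mapsto(du-\xi,\ \nabla^{\mathcal V}\xi+\rho_j^{-2}u\,G_j|_{\mathcal V}).
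\]
They preserve $|\xi|^2$ and $\rho_j^{-2}u^2+|\xi|^2$ respectively. Their curvatures are $O(\ep_j)$, since this is true of $\Ec$, of $R-R(x_j,1)$, and of the derivative of the projection onto $\mathcal V$. They converge to flat connections, whose parallel sections are the $1$-jets of the affine functions of $y$ and of the first spherical harmonics.

In frames converging to these parallel frames, the connection forms $A_j$ tend to zero. On the sphere $y=0$, the implicit function theorem gives a small change of frame after which $d^*A_j=0$. As $H^1(S^m)=0$ and $dA_j+A_j\wedge A_j=O(\ep_j)$, elliptic estimates give $A_j=O(\ep_j)$ on this sphere. Extend the frames by parallel transport along the rays in $\mathbb R^k$. Integrating the curvature along these rays gives $A_j=O(\ep_j)$ everywhere.

Normalize the frames at the base point with respect to the preserved quadratic forms. Their first components then provide maps $y'$ to $\mathbb R^k$ and $\vartheta$ to $\mathbb R^{m+1}$ with
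\[
|\vartheta|=\rho_j+O(\ep_j),\qquad|dy'|^2+|d\vartheta|^2=G_j(1)+O(\ep_j).
\]
The coordinates $(y',\vartheta/|\vartheta|)$ converge to the original ones. In them, $G_j(1)$ differs by $O(\ep_j)$ from the cylinder of radius $\rho_j$.

Now pass to the Ricci flows $g_j(t)=\tau G_j(s)$, where $\tau=-t=e^{1-s}$. Let $\bar g_j(t)$ be the shrinking cylinder of radius $\rho_j$ at $t=-1$. It is affine in $t$, while $\partial_t^2g_j=-2\Delta_L\Rc(g_j)$ is controlled by \eqref{eq:lich} and \eqref{eq:grow}. So $(g_j-\bar g_j)/\ep_j$ subconverges to a solution $\dot g$ of the linearized Ricci flow on
\[
\bar g=dw^2+\rho_0^2\tau g_{S^m},\qquad w=\sqrt\tau\,y,\quad-1\le t<0 .
\]
It grows at most exponentially on compact time intervals, as do its derivatives. Solve
\[
\partial_tY=\Delta Y+\Rc(Y)+\operatorname{div}\dot g-\tfrac12\nabla\operatorname{tr}\dot g,\qquad Y(-1)=0,
\]
and replace $\dot g$ by $\dot g+\Lie_Y\bar g$. Then $\partial_t\dot g=\Delta_L\dot g$. Since $\Ec$ vanishes on the cylinder, its linearization $\Ec_\infty$ is unchanged.

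We separate variables. Consider a component of $\dot g$ with $i$ spherical indices which lies in the $\mu$-eigenspace of $-\Delta_L$ on the unit sphere. In an orthonormal frame it equals $\tau^{\mu/(2m-2)-i/2}$ times a solution $u(w,t)$ of the heat equation on $\mathbb R^k$. This solution and its derivatives are $O(e^{2|w|})$ up to $t=0$. We have $\mu\ge m$ on one-forms and $\mu\ge2m$ on trace-free two-tensors. The eigenvalues on functions are $0,m,2m+2,\dots$. So the exponent is at least $1/4$, except for the components
\[
u\,dw^adw^b,\qquad u\,\vartheta^ag_{S^m},\qquad u\,g_{S^m},
\]
where $\vartheta^a$ is a first spherical harmonic. Their exponents are $0$, $m/(2m-2)-1\ge-1/4$, and $-1$.

In the first two, replace $u$ by the constant $u(0,0)$. The resulting tensors are Lie derivatives of $\bar g$ and do not contribute to $\Ec_\infty$. In the third, replace $u$ by its Taylor polynomial of parabolic degree two at $(0,0)$. After rescaling, this is the variation along $\gamma_{\ep p}$ for a polynomial $p$ with linear coefficients $O(\tau^{-1/2})$ and quadratic coefficients $O(1)$. Its constant term may be dropped, as $\Ec[1]=0$. By the spectral gaps on the sphere and Taylor's theorem, everything else is $O(\tau^{1/4}(1+|y|)^3e^{2\sqrt\tau|y|})$, together with its derivatives relative to $\gamma_0$. The lemma follows.
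\end{proof}

\begin{lemma}\label{lem:dyn}
There are $\ep_1,C>0$ such that the following hold at the base point of any limit solution.
\begin{enumerate}
\item If $\delta_m+|z|\le\ep_1$ on $[\sigma,\sigma']$, then $\delta_m(\sigma')\le Ce^{2(\sigma'-\sigma)/3}\delta_m(\sigma)$.
\item If $\delta_m+|z|\le\ep_1$ at some time, then $z\le C\delta_m$ at that time.
\item If $\liminf_{\sigma\to-\infty}\delta_0<\ep_1$, then the solution is flat.
\end{enumerate}
\end{lemma}

\begin{proof}
In the setting of Lemma \ref{lem:lin}, we have $\limsup\delta_m(x_j,S)/\ep_j\le Ce^{S/2}$ for large $S$. Distant points do not contribute to this supremum, by \eqref{eq:grow}. Fix $S$ with $Ce^{S/2}<e^{2S/3}$. Arguing by contradiction, we find that $\delta_m(\sigma+S)\le e^{2S/3}\delta_m(\sigma)$ whenever $\delta_m+|z|$ is small at time $\sigma$. Iteration and \eqref{eq:grow} give (1).

If (2) fails, there are solutions with $\delta_m(0)+z(0)\le\ep_1$ and $z(0)>j\delta_m(0)$. As long as $\delta_m+|z|\le\ep_1$, part (1) and \eqref{eq:z} give $z(\sigma)\ge e^\sigma z(0)/2$ and $\delta_m\le Cz/j$ for large $j$. Take a limit at the first time when $\delta_m+z=\ep_1$. We obtain a limit solution with a cylindrical slice on which $R>m/2$. Its curvature blows up at a finite value of $\sigma$, which is impossible.

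For (3), suppose $\ep_j=\delta_0(x_j,0)\to0$. After undoing the rescaling, $\Rm/\ep_j$ subconverges to a solution of the heat equation on $\mathbb R^4\times[-1,0)$ of exponential growth, which is bounded by $Ce^{|w|}$. Hence $\limsup\delta_0(x_j,S)/\ep_j\le Ce^{-S}$. So, for a fixed large $S$, $\delta_0(\sigma+S)\le\delta_0(\sigma)/2$ whenever $\delta_0(\sigma)$ is small. Now iterate from arbitrarily negative times.
\end{proof}

\subsection{The Liouville theorem}

We need a curvature quantity which detects the quadratic mode. For curvature tensors near the $O(4)$-orbit of $\Rm(\gamma_0)$, choose orthonormal bases $e_i$ of $\mathcal V$ and $e_a$ of $\mathcal H$, and define
\[
q=(m-1)\frac{\sum_{a,i}\sec(e_a,e_i)}{\sum_{i\ne j}\sec(e_i,e_j)} .
\]
This is smooth, $O(4)$-invariant and scale-invariant. We extend it to all curvature tensors with an invariant cut-off function. Under \eqref{eq:res},
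\[
(\partial_\sigma-\Delta)q=\mathsf a(\Rm)+\mathsf b(\Rm)(\nabla\Rm,\nabla\Rm)
\]
for smooth invariant $\mathsf a$ and $\mathsf b$.

\begin{lemma}\label{lem:q}
The function $\mathsf a$ and its differential vanish at $\Rm(\gamma_0)$. For the metrics $\gamma_{\ep p}$,
\[
q=-\ep\rho_0\Delta p+O(\ep^2),\qquad(\partial_\sigma-\Delta)q=\ep^2\big(|\nabla p|^2+2|\nabla^2p|^2\big)+O(\ep^3).
\]
\end{lemma}

\begin{proof}
By scale invariance we may use \eqref{eq:rf}. On a warped product $g_B+\rho^2g_{S^m}$, we have $q=-\rho\Delta_B\rho/(1-|\nabla\rho|^2)$, and the flow reads
\[
\partial_tg_B=-2\Rc(g_B)+\frac{2m}\rho\nabla^2\rho,\qquad\partial_t\rho=\Delta_B\rho-(m-1)\frac{1-|\nabla\rho|^2}\rho .
\]
Evaluate at $g_B=dy^2$ and $\rho=\rho_0+\ep p$. Modulo $O(\ep^3)$, the denominator of $q$ can be ignored, and
\begin{align*}
\partial_t\Delta_B\rho&=\Delta_B\partial_t\rho-\frac{2m}{\rho}|\nabla^2\rho|^2\\
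&=(m-1)\Big(\frac{\Delta_B\rho}{\rho^2}-\frac{2|\nabla\rho|^2}{\rho^3}\Big)-\frac2\rho|\nabla^2\rho|^2,\\
\partial_t(\rho\Delta_B\rho)&=(\Delta_B\rho)^2-|\nabla\rho|^2-2|\nabla^2\rho|^2,\\
\Delta(\rho\Delta_B\rho)&=(\Delta_B\rho)^2 .
\end{align*}
This gives the two expansions.

The differential of $\mathsf a$ at $\Rm(\gamma_0)$ is $O(k)\times O(m)$-invariant. It is therefore determined by its values on invariant tensors, which are the variations of the vertical, horizontal and mixed sectional curvatures. Since $q\equiv0$ along flows of products of space forms near $\gamma_0$, $\mathsf a$ vanishes on the first two families. The differential vanishes on the third by the expansion just proved.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:liou}]
Suppose $(N_j,G_j,x_j)$ are limit solutions with $\delta\not\equiv0$ and $\sup_{\sigma\le0}\delta(x_j,\sigma)\to0$.

\emph{Step 1: normalization.} By Lemma \ref{lem:dyn}(3), $\delta_0\ge\ep_1/2$ for very negative $\sigma$. By compactness, $R(x_j,\sigma)\ge c>0$ at these times, and only one of $\delta_2$, $\delta_3$ is small. By continuity it is always the same one, $\delta_m$, and we may take $m$ independent of $j$. Integrating \eqref{eq:z} backwards gives $\limsup_{\sigma\to-\infty}|z|\le C\sup_{\sigma\le0}\delta$. After translating time, we may thus assume that $\sup_{\sigma\le0}(\delta_m+|z|)\to0$. We may also assume that $\delta_m(0)>0$, since the vanishing of $\delta_m$ propagates forward by \eqref{eq:grow}.

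Now $2R/m\ge3/4$, so \eqref{eq:z} and Lemma \ref{lem:dyn}(1) give, for $\sigma\le0$,
\[
|z(\sigma)|\le e^{3\sigma/4}+C\int_\sigma^0e^{-3(\sigma'-\sigma)/4}\delta_m(\sigma')\,d\sigma'\le e^{3\sigma/4}+C\delta_m(\sigma).
\]
The same lemma gives $\delta_m(\sigma)\ge C^{-1}e^{2\sigma/3}\delta_m(0)$. So $|z|\le C\delta_m$ for very negative $\sigma$, with $C$ uniform. Translating once more, we find positive $\ep_j\to0$ with
\begin{equation}\label{eq:norm}
\delta_m\le\ep_j\ \text{ and }\ |z|\le C\ep_j\quad\text{for }\sigma\le0,\qquad\delta_m(0)\ge\ep_j/2 .
\end{equation}

\emph{Step 2: the limiting modes.} Let $\sigma_j\le0$ be arbitrary. Apply Lemma \ref{lem:lin} starting from $\sigma_j-S$, and let $S\to\infty$. Any limit of $\Ec/\ep_j$ at the times $\sigma_j$ then lies in the closure of the finite-dimensional space of the $\Ec[p]$, and so in that space. The gradient of $z$ is determined by $\Ec$. By \eqref{eq:modes} and \eqref{eq:norm}, we can therefore choose the constant term of $p$ so that, along a subsequence,
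\begin{equation}\label{eq:blow}
(\Ec,z)/\ep_j\to(\Ec[p],z[p])\quad\text{at the times }\sigma_j .
\end{equation}

Take $\sigma_j=0$. By \eqref{eq:grow} we have $\omega_m\le C\ep_je^{r/2}$, so the suprema defining $\delta_m/\ep_j$ pass to the limit. In particular $p$ is not constant. Lemma \ref{lem:dyn}(2), applied with other base points, gives
\[
z[p](y)\le C\sup_{y'}e^{-|y-y'|}|\Ec[p]|(y').
\]
By \eqref{eq:modes}, this implies $-p\le C(|\nabla p|+|\nabla^2p|)$ on $\mathbb R^k$. For a nonconstant polynomial of degree at most two, it follows that $\nabla^2p\ge0$ and $\nabla^2p\ne0$. Hence $\Delta p>0$. By Lemma \ref{lem:q}, after passing to a subsequence,
\begin{equation}\label{eq:neg}
q(x_j,0)\le-c\ep_j .
\end{equation}

\emph{Step 3: a Riccati inequality.} Let $\nu_\sigma$, $\sigma\le0$, be the conjugate heat kernel measures based at $(x_j,0)$. By \eqref{eq:dist} and Laplacian comparison, $(\partial_\sigma-\Delta)\cosh3r\ge\cosh3r-C$. Integrating backwards in time gives $\int\cosh3r\,d\nu_\sigma\le C$. Put
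\[
I_j(\sigma)=\int q\,d\nu_\sigma,\qquad\text{so that}\qquad I_j'=\int(\partial_\sigma-\Delta)q\,d\nu_\sigma .
\]
By \eqref{eq:norm}, $\omega_m+|z|\le C\ep_je^r$ everywhere for $\sigma\le0$. By Lemma \ref{lem:q}, it follows that $|q|\le C\ep_je^r$ and $|(\partial_\sigma-\Delta)q|\le C\ep_j^2e^{2r}$.

The same lemma shows that $(\partial_\sigma-\Delta)q$ is a quadratic form in $(\Ec,z)$ up to third-order terms. So along any sequence as in \eqref{eq:blow}, locally uniformly,
\[
q/\ep_j\to-\rho_0\Delta p,\qquad(\partial_\sigma-\Delta)q/\ep_j^2\to|\nabla p|^2+2|\nabla^2p|^2\ge(\Delta p)^2 .
\]
The moment bound controls the tails of both integrals. Since the $\sigma_j$ were arbitrary, we conclude that
\[
I_j'\ge\rho_0^{-2}I_j^2-o(\ep_j^2)\quad\text{uniformly on }(-\infty,0].
\]
By \eqref{eq:neg}, $I_j(0)\le-c\ep_j$. For large $j$ this forces $I_j(\sigma)\to-\infty$ as $\sigma\to-\infty$. But $q$ is bounded, a contradiction.
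\end{proof}

\subsection{Finiteness of the non-cylindrical points}

\begin{proof}[Proof of Theorem \ref{thm:tame}]
We now consider $\delta$ on $M$ itself, and establish three facts.

(a) \emph{For each $\ep\in(0,\ep_0]$ there are $\ep'>0$ and $\sigma_*$ such that, if $\delta(x,\sigma)\le\ep'$ for some $\sigma\ge\sigma_*$, then $\delta(x,\cdot)<\ep$ at all later times.}

Otherwise there are $\sigma_j\to\infty$ with $\delta(x_j,\sigma_j)\to0$, and first later times $\sigma_j'$ with $\delta(x_j,\sigma_j')=\ep$. By \eqref{eq:grow}, $\sigma_j'-\sigma_j\to\infty$. A limit based at $(x_j,\sigma_j')$ then contradicts Proposition \ref{prop:liou}.

Let $\ep_*$, $\sigma_*$ be the constants corresponding to $\ep_0$, and define the closed set
\[
\mathcal X=\{x:\ \delta(x,\sigma)\ge\ep_*\text{ for all }\sigma\ge\sigma_*\}.
\]
By (a) and Proposition \ref{prop:liou}, $\delta(x,\sigma)\to0$ as $\sigma\to\infty$ for every $x\notin\mathcal X$.

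(b) \emph{On limit solutions of the form $\Phi_s^*h$, with $(N,h,f)$ a shrinking soliton, $\delta(p,0)\to0$ uniformly as $|\nabla f(p)|\to\infty$.}

The field $Z=\nabla f$ is a gradient for each metric $\Phi_s^*h$, with uniformly bounded covariant derivative. Along a sequence with $|Z(p)|\to\infty$, the fields $Z/|Z(p)|$ therefore subconverge to a nonzero gradient field which is parallel at all times. The limit is the product of a line with a three-dimensional ancient solution, and it has nonnegative curvature operator by \cite{C}. A noncollapsed Type I ancient solution with nonnegative curvature operator is locally symmetric (\cite[Theorem 1.2]{L}; see also \cite{LR}). So the three-dimensional factor is covered by $\mathbb R^3$, $\mathbb R\times S^2$ or $S^3$, and $\delta=0$ in the limit.

(c) \emph{If $x_j\to x$ in $M$, $\sigma_j\to\infty$, and $d_{G(\sigma_j)}(x_j,x)\to\infty$, then $\delta(x_j,\sigma_j)\to0$.}

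Given $\Lambda$, choose $\sigma_j'\le\sigma_j$ with $\sigma_j'\to\infty$ and $d_{G(\sigma_j')}(x_j,x)=\Lambda$. Along a subsequence, the flows based at $(x,\sigma_j')$ converge to a shrinking soliton \cite{N,EMT}. The points $x$ and $x_j$ converge to points $p$ and $p'$ at distance $\Lambda$. If $x\notin\mathcal X$, then $\delta\equiv0$ on this soliton. If $x\in\mathcal X$, then $|\nabla f(p)|\le C$ by (b). On the other hand, \eqref{eq:dist} gives
\[
|\nabla f(p)|+|\nabla f(p')|\ge\Lambda/2-C.
\]
By (b) again, $\delta(p',0)$ is as small as we please when $\Lambda$ is large. In either case (c) follows from (a).

By \eqref{eq:dist}, the distance $d_{G(\sigma)}(x,x')$ either stays bounded or tends to infinity as $\sigma\to\infty$. Call $x$ and $x'$ equivalent in the first case. If $\mathcal X$ met infinitely many classes, we could find $x_j\in\mathcal X$ converging to a point $x$ inequivalent to all of them. Choosing $\sigma_j$ large enough would then contradict (c). So there is a finite set $\Sc$ of representatives of the classes which meet $\mathcal X$.

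Finally, suppose that $\sigma_j\to\infty$ and $d_{G(\sigma_j)}(x_j,\Sc)\to\infty$. We may assume that $x_j\to x$, and that $d_{G(\sigma_j)}(x_j,x)$ either diverges or is bounded. In the first case $\delta(x_j,\sigma_j)\to0$ by (c). In the second, $x\notin\mathcal X$, so $\delta(x,\sigma_j)\to0$. Either way $|\nabla\Rm|(x_j,\sigma_j)\to0$, which proves tameness.
\end{proof}

\section{Backwards uniqueness at the singular time}\label{sec:proofs}

It remains to assemble the pieces.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:general}]
The solutions in Theorem \ref{thm:main} are tame by Theorem \ref{thm:tame}. If $n<4$, we apply it to the product with a flat torus. So in both theorems, $g$ and $\varphi^*\gt$ are sectorial at every $x\in U$, by Theorem \ref{thm:sector}. By Proposition \ref{prop:red}, they agree at $x$ for $t$ near $T$. A complete solution of bounded curvature is real-analytic in time at positive times \cite{K2}. Hence they agree at $x$ on $(0,T)$, and on $[0,T]$ by continuity.

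Fix $t_1\in(0,T)$. The metrics $g(t_1)$ and $\gt(t_1)$ are complete and real-analytic \cite{B}. A local lift of $\varphi$ therefore extends to an isometry of the universal covers at time $t_1$. The curvature is bounded on compact subintervals of $[0,T)$, so by \cite{CZ} and \cite{K1} the same map is an isometry at every time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:app}]
Part (1) is the case $\gt=g$ of what we have just proved.

For (2), the soliton metric and its vector field are real-analytic in suitable coordinates \cite{I}. On a smaller open set $U'$, they generate a self-similar solution $\gt(t)$ with $\gt(T)=g(T)$, which is defined and analytic for $|t-T|<\ep$. In particular $\gt$ is sectorial. By Proposition \ref{prop:red} and analyticity in time, $g(t)=\gt(t)$ on $U'$ for $T-\ep<t<T$.

A soliton structure on a connected open subset of a simply connected real-analytic Riemannian manifold extends to the whole manifold \cite{K3}. So $(M,g(t))$ is a soliton for these $t$. By \cite[Theorem 3]{K1}, it is also a soliton at all earlier times.
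\end{proof}

\begin{thebibliography}{BCCD}

\bibitem[A]{A} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990).

\bibitem[B]{B} S. Bando, \emph{Real analyticity of solutions of Hamilton's equation}, Math. Z. \textbf{195} (1987).

\bibitem[BCCD]{BCCD} R. Bamler, C. Cifarelli, R. Conlon and A. Deruelle, \emph{A new complete two-dimensional shrinking gradient K\"ahler-Ricci soliton}, Geom. Funct. Anal. \textbf{34} (2024).

\bibitem[BL]{BL} R. Bamler and Y. Lai, \emph{Cylindrical Ricci flows and the PDE-ODI principle}, arXiv:2611.29246.

\bibitem[C]{C} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. \textbf{82} (2009).

\bibitem[CaZ]{CaZ} H.-D. Cao and D. Zhou, \emph{On complete gradient shrinking Ricci solitons}, J. Differential Geom. \textbf{85} (2010).

\bibitem[CZ]{CZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. \textbf{74} (2006).

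\bibitem[D]{D} D. DeTurck, \emph{Deforming metrics in the direction of their Ricci tensors}, J. Differential Geom. \textbf{18} (1983).

\bibitem[DH]{DH} J. M. Daniels-Holgate and O. Hershkovits, \emph{Backwards uniqueness for mean curvature flow with asymptotically conical singularities}, preprint, 2025.

\bibitem[DHS]{DHS} J. M. Daniels-Holgate, O. Hershkovits and G. Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.

\bibitem[EMT]{EMT} J. Enders, R. M\"uller and P. Topping, \emph{On Type I singularities in Ricci flow}, Comm. Anal. Geom. \textbf{19} (2011).

\bibitem[ESS]{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak, \emph{Backward uniqueness for parabolic equations}, Arch. Ration. Mech. Anal. \textbf{169} (2003).

\bibitem[H]{H} R. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982).

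\bibitem[I]{I} T. Ivey, \emph{Local existence of Ricci solitons}, Manuscripta Math. \textbf{91} (1996).

\bibitem[K1]{K1} B. Kotschwar, \emph{Backwards uniqueness of the Ricci flow}, arXiv:0906.4920; Int. Math. Res. Not. (2010).

\bibitem[K2]{K2} B. Kotschwar, \emph{Time-analyticity of solutions to the Ricci flow}, Amer. J. Math. \textbf{137} (2015).

\bibitem[K3]{K3} B. Kotschwar, \emph{Ricci flows which terminate in cones}, arXiv:2401.00607.

\bibitem[KW1]{KW1} B. Kotschwar and L. Wang, \emph{Rigidity of asymptotically conical shrinking gradient Ricci solitons}, J. Differential Geom. \textbf{100} (2015).

\bibitem[KW2]{KW2} B. Kotschwar and L. Wang, \emph{A uniqueness theorem for asymptotically cylindrical shrinking Ricci solitons}, arXiv:1712.03185.

\bibitem[L]{L} Y. Li, \emph{Ancient solutions to the K\"ahler Ricci flow}, arXiv:2008.06951.

\bibitem[LP]{LP} M. Lees and M. Protter, \emph{Unique continuation for parabolic differential equations and inequalities}, Duke Math. J. \textbf{28} (1961).

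\bibitem[LR]{LR} S. Lynch and A. Royo Abrego, \emph{Ancient solutions of Ricci flow with Type I curvature growth}, arXiv:2211.06253.

\bibitem[LSU]{LSU} O. Lady\v zenskaja, V. Solonnikov and N. Ural'ceva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem[M]{M} K. Masuda, \emph{Analytic solutions of some nonlinear diffusion equations}, Math. Z. \textbf{187} (1984).

\bibitem[MZ]{MZ} F. Merle and H. Zaag, \emph{Optimal estimates for blowup rate and behavior for nonlinear heat equations}, Comm. Pure Appl. Math. \textbf{51} (1998).

\bibitem[N]{N} A. Naber, \emph{Noncompact shrinking four solitons with nonnegative curvature}, J. Reine Angew. Math. \textbf{645} (2010).

\bibitem[P]{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[S]{S} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989).

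\bibitem[Si]{Si} B. Simon, \emph{The definition of molecular resonance curves by the method of exterior complex scaling}, Phys. Lett. A \textbf{71} (1979).

\bibitem[St]{St} H. Stuke, \emph{Complex time blow-up of the nonlinear heat equation}, arXiv:1812.10707.

\end{thebibliography}

\end{document}
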